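\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\term}[1]{{\bfseries\upshape #1}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sR}{{}^*\mathbb{R}}
\newcommand{\sZ}{{}^*\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\codim}{codim}

\title{Partition regularity of homogeneous systems\\ of polynomial equations and inequalities}
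\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
We study the monochromatic solutions of systems of homogeneous polynomial equations, of arbitrary and possibly different degrees, together with strict homogeneous inequalities. When the equations have large rank, we prove that the system is partition regular if and only if, over every completion of $\Q$, it has a nonsingular solution in power series whose leading coefficients are all equal to $1$. This gives a decidable analogue of Rado's theorem for smooth complete intersections of large dimension, and for all systems of strict homogeneous inequalities.
\end{abstract}

\section{Introduction}

A system of equations is partition regular if every finite coloring of the positive integers admits a solution whose coordinates have the same color. Linear systems with this property were classified by Rado \cite{Ra33}, by means of the columns condition, and linear inequalities were added by Hindman and Leader \cite{HL98}. Finding a similar classification for polynomials is one of the main open problems of arithmetic Ramsey theory (see for example \cite{DL18}, \cite{BLM21} and \cite{CLP21}). Necessary conditions, of real and of $p$-adic nature, were found in \cite{Le91}, \cite{DL18} and \cite{BLM21}. Chow, Lindqvist and Prendiville \cite{CLP21} solved the problem for one diagonal form in many variables, and Chapman \cite{Ch20} for sufficiently nonsingular systems of diagonal forms of the same degree. These equations are linear in the powers of the variables, and the answer is again Rado's condition.

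Here we solve the problem for all homogeneous systems of large rank. The forms need not be diagonal, their degrees may differ, and any finite number of strict homogeneous inequalities may be imposed. Such a system has monochromatic nonsingular solutions in every finite coloring if and only if, over $\R$ and over every $\Q_p$, the equations have a nonsingular solution of the form
$$x_i(t)=t^{w_i}(1+a_{i1}t+a_{i2}t^2+\cdots),\qquad i=1,\dots,n,$$
and the real solution satisfies the inequalities for small $t>0$. We call these solutions monic arcs. The result applies to every smooth projective variety over $\Q$, irreducible over $\C$ and not contained in a hyperplane, whose dimension is large with respect to its degree. The rank we require depends only on the number of equations and on their degrees, but it is very large and we do not compute it. We say nothing about equations in few variables, such as the Pythagorean one, and linear equations are allowed only if all their combinations have many terms.

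A general system mixes two behaviors. If no diagonal form vanishes on its zero set, the number of solutions inside a set of integers depends only on the distribution of the set in intervals and residue classes. The diagonal forms that do vanish make polynomial phases relevant as well. Near a monic arc the coordinates of a solution have very different real and $p$-adic sizes, and a coloring may use different frequencies at different sizes. The main step of the proof shows that these frequencies can only rarely be in resonance with the higher order terms of the arc.

Several tools come from earlier work. We regularize families of forms as Schmidt does in \cite{Sc85}. The use of regularization for sums with a weight on each variable goes back to Cook and Magyar \cite{CM14}. Averages over multiplicative F\o lner sets were used for homogeneous equations by Frantzikinakis and Host \cite{FH17}. Approximation by polynomial phases was used by Chow, Prendiville and Vazquez \cite{CPV26} to solve systems of equations in dense sets.

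In section \ref{sec:prelim} we define monic arcs, we prove that they exist for every partition regular system, and we state the results we quote.

In section \ref{sec:rank} we prove that weights with a large average over the solutions must correlate with polynomial phases coming from diagonal forms that vanish on the zero set.

In section \ref{sec:adelic} we express these averages as integrals over a compact space, and we describe a coloring at most sizes.

In section \ref{sec:main} we prove the criterion, theorem \ref{thm:main}, and we show that it is decidable.

In section \ref{sec:comp} we compare it with Rado's condition. Already for one linear and one quadratic diagonal equation the two are different, and the arcs may have to depend on the place.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

We write $\N=\{1,2,\dots\}$, $\N_0=\N\cup\{0\}$, $[X]=\{1,\dots,X\}$, $\T=\R/\Z$ and $e(t)=\exp(2\pi i t)$. The distance to the nearest integer is $\|\cdot\|$, and $\E$ denotes an average. A \term{weight} is a complex function bounded by $1$. If $F$ is a family of forms, $\deg F$ is the sum of their degrees. The constants in $\ll$ and $O(\cdot)$ may depend on the forms, but not on weights, frequencies or lengths of sums.

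A \term{place} $v$ is a prime or $\infty$, with $\Q_\infty=\R$. We put $\pi_p=p$ and $\pi_\infty=1/2$, and we denote by $\{\cdot\}_v:\Q_v\to\T$ the fractional part. The space $\A=[0,1]\times\prod_p\Z_p$ carries its uniform probability measure.

We use an ultrapower $\sR$ of $\R$, internal functions and Loeb measures, see \cite{DGL19}. A number is \term{appreciable} if it is not infinitesimal. Given an infinite hyperinteger $X$, the \term{major frequencies} of degree $k$ form the $\Q$-vector space
$$M_k=\{r+\lambda X^{-k}\ |\ r\in\Q\cdot\sZ,\ \lambda\text{ finite}\}.$$
For $\alpha=r+\lambda X^{-k}\in M_k$ we put $\alpha_\infty=\st\lambda$, and we denote by $\alpha_p$ the image of $r$ in $\Q_p$. Every $x\in[X]$ has an image $\bar x\in\A$, with $\bar x_\infty=\st(x/X)$, and
\begin{equation}\label{eq:local}
\st(\alpha x^k \bmod 1)=\sum_v\{\alpha_v\bar x_v^k\}_v .
\end{equation}
By the Stone--Weierstrass theorem, every continuous function of $\bar x$ is a uniform limit of combinations of the \term{major linear phases} $e(\alpha x)$, $\alpha\in M_1$. The same holds in several variables, using $M_w$ for a variable of size $X^w$.

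\subsection{Monic arcs of general systems}

A \term{homogeneous system} in the variables $x_1,\dots,x_n$ is
$$F_1(x)=\dots=F_R(x)=0,\qquad Q_1(x)>0,\ \dots,\ Q_{R'}(x)>0,$$
where the $F_j$ are integer forms with degrees between $1$ and $d$, the $Q_j$ are real forms, and $R,R'\geq0$. We denote by $V$ the zero set of the $F_j$. A point of $V$ is \term{nonsingular} if the Jacobian matrix of the $F_j$ has rank $R$ there. The system is \term{partition regular} if every finite coloring of $\N$ admits a monochromatic nonsingular solution. Distinct coordinates can be required by adding the inequality $\prod_{i<j}(x_i-x_j)^2>0$.

A \term{monic arc} at the place $v$ is an $n$-tuple of convergent power series over $\Q_v$,
$$x_i(t)=t^{w_i}(1+O(t)),\qquad w_i\in\N_0,$$
such that $x(t)$ is a nonsingular point of $V$ for all small $t\neq0$. If $v=\infty$ we also require $Q_j(x(t))>0$ for small $t>0$.

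\begin{proposition}\label{prop:necessary}
A partition regular homogeneous system has a monic arc at every place.
\end{proposition}

\begin{proof}
Let $G=\Q_p^*$ if $v=p$, and $G=\R_{>0}$ if $v=\infty$. Color the integers by the approximate values of finitely many continuous characters $G\to\T$, take a monochromatic solution, and divide it by its first coordinate. We obtain a net of nonsingular solutions in $G^n$ along which every character of $G^n$ tends to $0$.

Let $U$ be the smooth variety over $\Q_v$ of the nonsingular points of $V$ at which the $x_i$ do not vanish; if $v=\infty$ we also remove the zeros of the $Q_j$. By \cite{Hi64}, $U$ has a smooth projective compactification whose boundary has simple normal crossings. A subnet converges to a $\Q_v$-point $y^0$ of this compactification. Choose coordinates $y$ centered at $y^0$ in which the boundary is $y_1\cdots y_s=0$. Then
$$x_i=c_i(y)\,y_1^{a_{i1}}\cdots y_s^{a_{is}},\qquad c_i(0)\neq0,\quad a_{ij}\in\Z .$$
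If $v=\infty$ the $Q_j$ have the same shape. In this case, passing to a subnet and changing signs, we may suppose $y_1,\dots,y_s>0$ along the net. Then the $c_i(0)$ are positive, and the $Q_j$ are positive on this orthant near $y^0$.

The monomial map $G^s\to G^n$ with matrix $(a_{ij})$ has closed image. A character vanishing on this image takes the same value at $x$ and at $c(y)$, hence it vanishes at $c(0)$. Therefore $c(0)$ is in the image, and
\begin{equation}\label{eq:star}
\exists\, b\in G^s:\ \forall i:\quad c_i(0)\,b_1^{a_{i1}}\cdots b_s^{a_{is}}=1 .
\end{equation}
Put $y_j=b_jt$ for $j\leq s$ and $y_j=0$ for $j>s$. After multiplying all the $x_i$ by a power of $t$, we have a monic arc.
\end{proof}

\subsection{The rank of a system}

The \term{strength} $\str G$ of a rational form of degree at least $2$ is the least $s$ such that $G$ is a sum of $s$ products of two rational forms of positive degree. It is subadditive. Setting $t$ variables equal to zero does not increase it, and lowers it by at most $t$. If $\Sing G$ is the complex zero set of the gradient, then $\codim\Sing G\leq2\str G$. Conversely, $\str G$ is bounded in terms of $\codim\Sing G$ and of the degree, see \cite{BL24}.

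A \term{combination} of a family of forms will always be a nontrivial rational linear combination of members of the same degree. The \term{rank} of a form is its strength if the degree is at least $2$, and the number of its nonzero coefficients if it is linear. The rank of a homogeneous system is the least rank of a combination of the $F_j$. It is infinite if $R=0$.

\begin{lemma}\label{lem:codim}
Let $G_1,\dots,G_b$ be rational forms of degree $k\geq2$. If all their combinations have strength large enough in terms of $b,k,\sigma$, then the locus where their Jacobian matrix has rank less than $b$ has codimension at least $\sigma$.
\end{lemma}

\begin{proof}
Consider the span of the $\lambda\in\C^b$ with $\codim\Sing(\lambda\cdot G)\leq\sigma+b$. It is stable under the automorphisms of $\C$, hence defined over $\Q$. Its elements satisfy $\codim\Sing(\lambda\cdot G)\leq b(\sigma+b)$, so it is zero. The locus in the statement is the union of the sets $\Sing(\lambda\cdot G)$ for $\lambda\in\mathbb{P}^{b-1}$.
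\end{proof}

\subsection{Exponential sums and local densities}\label{sub:quoted}

For integer forms $G_1,\dots,G_b$ and $\beta\in\T^b$, the \term{height} of $\beta$ at scale $X$ is
$$H_X(\beta)=\min_{q\in\N}\max\big(q,\ \max_j X^{\deg G_j}\|q\beta_j\|\big).$$
The set $\{H_X\leq H\}$ has measure $\ll H^{b+1}X^{-\deg G}$. We will use the following known results.

\begin{enumerate}
\item[(W)] Let $P=\sum c_\nu z^\nu$ be a polynomial of finite degree over $\sR$, where $z_j$ ranges over $[X^{w_j}]$ or over the hyperintegers in $[-CX^{w_j},CX^{w_j}]$, with $C,w_j\in\N$. If $\E\,e(P)$ is appreciable, then $c_\nu\in M_{\nu\cdot w}$ for all $\nu\neq0$. This is Weyl's inequality, see \cite[thm. 8.6 and erratum]{GT12}.

\item[(B)] Let $G_1,\dots,G_b$ have degree $k\geq2$, and let their Jacobian matrix drop rank in codimension $\sigma$. If $H_Y(\beta)\gg Y^{1/3}$ and $P$ is a real polynomial of degree less than $k$, then $\E_{y\in[Y]^n}e(\beta\cdot G(y)+P(y))\ll Y^{-c\sigma}$, with $c=c(b,k)>0$. See \cite[lemma 4.3]{Bi62}; the polynomial $P$ disappears in the differencing.

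\item[(V)] There is $s=s(d)$ such that, for all integers $y_1,\dots,y_d$, the equations $\sum_{j\leq s}(x_j^k-x_{s+j}^k)=y_k$, $k\leq d$, have $\ll X^{2s-d(d+1)/2}$ solutions in $[X]^{2s}$. This is Vinogradov's mean value theorem, see \cite[chap. 7]{Va97}.

\item[(H)] For $f\in L^1(\Q_v)$, the integral $\int f(x)\,e(\{\sum_{k=1}^dc_kx^k\}_v)\,dx$ tends to $0$ when $\max|c_k|_v\to\infty$. If $f$ is the indicator function of $\Z_p$ and some $c_k$ is not in $\Z_p$, it is $O_d(p^{-1/2d})$. These follow from the estimates of van der Corput and of Hua, see \cite[chap. 7]{Va97}.

\item[(C)] Suppose that the rank of the system is large in terms of $R$ and $d$, and give mass $X^{\deg F-n}$ to each point of $V\cap[X]^n$. The image of this measure in $\A^n$ is a product $\mu=\bigotimes_v\mu_v$, independent of $X$, and $\prod_p\mu_p(\Z_p^n)$ converges absolutely. The measure $\mu_\infty$ has a positive smooth density on the nonsingular real points of $V$, and for compact open $U\subset\Z_p^n$
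$$\mu_p(U)=\lim_{j\to\infty}p^{jR}\,\mathrm{vol}\{x\in U\ |\ F(x)\equiv0\bmod p^j\}.$$
See \cite[thm. 1.2]{BH17} and \cite{Sc85}; the hypotheses follow from lemma \ref{lem:codim}.
\end{enumerate}

By Hensel's lemma, the support of $\mu_p$ contains the nonsingular points of $V(\Z_p)$. The formula also shows that the image of $\mu_p$ under multiplication by a nonzero $a\in\Z_p$ is at most $|a|_p^{-n}\mu_p$.

\section{Systems of large rank}\label{sec:rank}

\subsection{Strength modulo diagonal forms}

A form is \term{diagonal} if it is $\sum a_ix_i^k$; linear forms are diagonal. The \term{reduced strength} of $G$ is the minimum of $\str(G-D)$ over the rational diagonal forms $D$ of the same degree. For $A\subset[n]$, the \term{mixed part} $G^A$ is the sum of the terms of $G$ that involve both a variable in $A$ and a variable outside $A$. In this subsection, bounds never depend on $n$.

A tensor $c:[n]^h\to\Q$ has \term{partition rank} at most $s$ if it is a sum of $s$ products of two functions depending on complementary non-empty sets of indices. The next lemma is a case of a theorem of Karam \cite{Ka22}. We give a short proof, differentiating an equation of least degree as in \cite{Dr19}.

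\begin{lemma}\label{lem:tensor}
Let $h\geq2$, and let $c$ be a rational-valued function of $h$ distinct indices in $[n]$. Suppose that its restriction to $A_1\times\dots\times A_h$ has partition rank at most $s$ whenever the $A_j$ are disjoint. Then $c$ extends to a tensor on $[n]^h$ whose partition rank is bounded in terms of $h$ and $s$.
\end{lemma}

\begin{proof}
Let $m=2s+1$. Call a family of vectors $u_{j,l}\in\Q^n$, $j\leq h$, $l\leq m$, admissible if vectors with different $j$ have disjoint supports. It defines, by multilinearity, a tensor $c(u)=(c(u_{1,l_1},\dots,u_{h,l_h}))$ on $[m]^h$ of partition rank at most $s$. Such tensors depend on at most $2sm^{h-1}<m^h$ parameters, so they satisfy a nonzero polynomial equation of bounded degree.

Let $P$ be a nonzero polynomial of least degree vanishing on all the $c(u)$. After relabeling, its derivative $P'$ with respect to the entry $(1,\dots,1)$ is nonzero, hence $P'(c(u))\neq0$ for some admissible $u$. This expression has bounded degree in the coordinates of $u$. Keeping only the coordinates that occur in one of its monomials, we can choose $u$ supported on a set $T$ of bounded size.

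For distinct $i_1,\dots,i_h\notin T$, add $t_j$ to the $i_j$-th coordinate of $u_{j,1}$. The family remains admissible. The coefficient of $t_1\cdots t_h$ in the equation $P=0$ expresses $P'(c(u))\,c(i_1,\dots,i_h)$ as a bounded sum of products of functions of complementary non-empty sets of indices. The tuples meeting $T$ need at most $h|T|$ further terms.
\end{proof}

\begin{lemma}\label{lem:mixed}
If $G$ has degree $k$ and $\str G^A\leq s$ for all $A$, then the reduced strength of $G$ is bounded in terms of $k$ and $s$.
\end{lemma}

\begin{proof}
We use induction on the largest number $h$ of distinct variables in a monomial of $G$. If $h=1$ the form is diagonal. Let $h\geq2$, fix positive exponents $a_1,\dots,a_h$ with sum $k$, and let $c(i_1,\dots,i_h)$ be the coefficient of $x_{i_1}^{a_1}\cdots x_{i_h}^{a_h}$ in $G$. For disjoint $A_1,\dots,A_h$ consider
$$G'(x)=\sum_{i_j\in A_j}c(i)\,x_{i_1}^{a_1}\cdots x_{i_h}^{a_h},\qquad L(y)=\sum_{i_j\in A_j}c(i)\,y_{i_1}\cdots y_{i_h}.$$
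By the maximality of $h$, $G'$ is a multihomogeneous component of $G^{A_1}$, so it has bounded strength. The finite map $y_i=x_i^{a_j}$, $i\in A_j$, sends $\Sing G'$ into the cone $\{\forall i:y_i\partial_iL=0\}$. Hence this cone has a component of bounded codimension $\sigma$. At most $\sigma$ coordinates vanish identically on it, so all but $\sigma$ of the $\partial_iL$ do, and $\codim\Sing L\leq2\sigma$. Thus $L$ has bounded strength and, taking multilinear components, bounded partition rank.

Extend $c$ by lemma \ref{lem:tensor}. The form $\sum_{i\in[n]^h}c(i)x_{i_1}^{a_1}\cdots x_{i_h}^{a_h}$ has bounded strength. Subtracting a multiple of it from $G$ removes the monomials with these exponents, and otherwise changes only monomials with fewer than $h$ variables. Do this for every multiset of $h$ exponents. The mixed parts still have bounded strength, and the inductive hypothesis applies.
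\end{proof}

\begin{lemma}\label{lem:regular}
Let $g:\N_0\to\N$ be increasing. There exist a set $T\subset[n]$, integer diagonal forms $D_1,\dots,D_a$ in the variables outside $T$, and integer forms $G_1,\dots,G_b$ of degree at least $2$, all of degree at most $d$, such that:
\begin{enumerate}
\item $N=|T|+a+b$ is bounded in terms of $R$, $d$ and $g$;
\item $F_j=\Phi_j(x_T,D,G)$, where $\Phi_j$ is a weighted homogeneous rational polynomial;
\item the combinations of $D$ have more than $g(N)$ nonzero coefficients, and those of $G$ have reduced strength greater than $g(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $T=\emptyset$, with the linear $F_j$ in $D$ and the others in $G$. If a combination of $G$ violates the third property, replace one of the forms occurring in it by a diagonal form of the same degree and at most $2g(N)$ forms of lower degree. If a combination of $D$ violates it, add its variables to $T$ and discard one of the forms occurring in it. Linear forms are always put in $D$, and the terms indexed by $T$ are removed from the diagonal forms.

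List the numbers of forms in $G$ and in $D$ of degree $d$, then those of degree $d-1$, and so on. This list decreases lexicographically at each step, and the new value of $N$ is bounded in terms of the old one. Hence the number of steps is bounded.
\end{proof}

\subsection{Exponential sums with weights}

We will use twice the following remark. If $P$ is a real polynomial with bounded degree and coefficients, then on $[-1,1]^n$ the function $e(P)$ is a power series whose coefficients have bounded absolute sum. Every monomial is a product of weights. We say that such a factor can be \term{absorbed} in the weights.

\begin{lemma}\label{lem:weyl}
Let $G_1,\dots,G_b$ be integer forms with degrees between $2$ and $d$, whose combinations have reduced strength large enough in terms of $b,d,t,\kappa$. Fix at most $t$ variables at values in $[X]$, and let the others range over $[X]$. Then, for all weights $f_i$,
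$$\E_x\prod_if_i(x_i)\,e(\beta\cdot G(x))\ll H_X(\beta)^{-\kappa}.$$
\end{lemma}

\begin{proof}
The parts of top degree in the free variables still have large reduced strength. We first treat forms of a single degree $k$, on a box $[Y]^n$, allowing an arbitrary real polynomial of lower degree in the phase. Let $\Sigma$ be the average and $h=H_Y(\beta)\leq Y^k$.

Given $s$, we can choose at most $b$ sets $A$ such that every combination has a mixed part of strength greater than $s$ for one of them. Indeed, consider the span of the combinations for which the sets already chosen fail. For these sets, its elements have mixed parts of strength at most $bs$. If it contains a nonzero element, lemma \ref{lem:mixed} gives a new set for which that element has a mixed part of strength greater than $bs$, and adding this set reduces the span.

For each chosen $A$ write the variables as $(y,z)$, with $y$ indexed by $A$. By two applications of the Cauchy--Schwarz inequality, $|\Sigma|^4$ is at most an average without weights, whose phase has top part
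$$\beta\cdot\big(G(y,z)-G(y',z)-G(y,z')+G(y',z')\big).$$
Multiply these inequalities, using separate variables. We get one system of $b$ forms that restricts to every chosen $G^A$, so its combinations have strength greater than $s$. If $h\gg Y^{1/3}$, lemma \ref{lem:codim} and (B) give $\Sigma\ll h^{-\kappa}$ for $s$ large.

If $Y\geq6h^3$, write $\beta=a/q+\eta$ with $q\leq h$ and $|\eta|\leq hY^{-k}$. Let $Y'=\lceil2h^2\rceil$, choose $m\equiv1\bmod q$ with $Y/2\leq mY'\leq Y$, and cover $[Y]$ by $2m$ disjoint progressions of difference $m$ and length $Y'$, extending the weights by zero. On a product of these progressions the top frequency is $\beta'=a/q+m^k\eta$. We claim that $H_{Y'}(\beta')\geq2^{-k}h$. Otherwise take $q'$ realizing this height. Then $\|q'a/q\|\leq2h^2Y'^{-k}<1/q$, so $q'a/q$ is integral, and
$$Y^k\|q'\beta\|\leq(Y/m)^k\|q'\beta'\|<h,\qquad q'<h,$$
against the definition of $h$. The previous case now applies with $Y'$.

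For several degrees, let $H_k$ be the height of the part of $\beta$ of degree $k$, so that $H_X(\beta)\leq\prod H_k$. Choose $k$ maximizing $(4d^2)^k\log H_k$. Then $H_k\geq H_X(\beta)^{c(d)}$ with $c(d)>0$, and $Q=\prod_{k'>k}H_{k'}$ satisfies $Q^{2d}\leq H_k^{1/2}$. Let $q_0\leq Q$ be the product of the denominators realizing the $H_{k'}$, $k'>k$. Split $[X]$ into progressions of difference $q_0$ and length $Y=\lceil X/Q^2\rceil$. On a product of them, the forms of degree greater than $k$ contribute a constant and a factor that can be absorbed. The frequency of degree $k$ is multiplied by $q_0^k$, and its height at scale $Y$ is at least $H_kQ^{-2k}\geq H_k^{1/2}$. We conclude by the case of a single degree, with a larger $\kappa$.
\end{proof}

For diagonal forms $D_1,\dots,D_a$ we write $\theta\cdot D(x)=\sum_iP_{i,\theta}(x_i)$, and for a weight $f_i$ we put $\widehat f_i(\theta)=\E_{x\in[X]}f_i(x)e(P_{i,\theta}(x))$.

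\begin{lemma}\label{lem:mean}
Let $s$ be as in (V), and suppose that the combinations of $D$ have more than $4sa$ nonzero coefficients. Among the variables of $D$ there are two disjoint sets $U$, with $|U|\leq2sa$, such that for all weights
$$\int_{\T^a}\prod_{i\in U}|\widehat f_i(\theta)|\,d\theta\ll X^{-\deg D}.$$
\end{lemma}

\begin{proof}
Choose greedily $4s$ disjoint sets $B$ of at most $a$ variables, on each of which the $D_j$ are linearly independent. By orthogonality, $X^{2s|B|}\int\prod_{i\in B}|\widehat f_i|^{2s}$ is at most the number of points of $[X]^{2s|B|}$ whose power sums $y_{i,k}$, defined as in (V), satisfy the linear equations given by the coefficients of $D$. There are $\ll X^{|B|d(d+1)/2-\deg D}$ possible $y$, so by (V) the integral is $\ll X^{-\deg D}$. Take for $U$ a union of $2s$ sets $B$, and use H\"older's inequality.
\end{proof}

\subsection{Correlation with polynomial phases}

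We denote by $\cD_k$ the space of the $a\in\Q^n$ such that $\sum a_ix_i^k$ vanishes on $V(\C)$. For an infinite $X$ and internal weights on $[X]$ we put
$$\Lambda(f_1,\dots,f_n)=X^{\deg F-n}\sum_{x\in V\cap[X]^n}\prod_if_i(x_i).$$

\begin{theorem}\label{thm:inverse}
Suppose that the rank of the system is large enough in terms of $R$ and $d$. If $\Lambda(f_1,\dots,f_n)$ is appreciable, there are vectors $\alpha_k\in\cD_k\otimes\sR+M_k^n$, $k\leq d$, such that $\E_{x\in[X]}f_i(x)\,e(\sum_k\alpha_{k,i}x^k)$ is appreciable for every $i$.
\end{theorem}

\begin{proof}
Apply lemma \ref{lem:regular}, with $g$ so large that lemma \ref{lem:mean} applies, and that lemma \ref{lem:weyl} applies with $t=|T|+|U|$ and $\kappa=2|U|+b+2$. We suppose that the rank of the system exceeds the resulting bound for $N$. Denote the variables of $\Phi$ by $z=(u,\delta,\gamma)$.

If a combination of the $\Phi_j$ had no linear term in $\delta,\gamma$, the same combination of the $F_j$ would have rank at most $N$. Hence we can solve $\Phi=0$, degree by degree, for $R$ of the coordinates $\delta,\gamma$. They become weighted homogeneous rational polynomials in the other coordinates $z'$, which include $u$. The degrees of the coordinates $z'$ have sum $\nu=|T|+\deg D+\deg G-\deg F$. Let $Z$ be the set of the hyperinteger solutions with $u\in[X]^T$ and with every other free coordinate, of degree $w$, in $[-CX^w,CX^w]$. For a large finite $C$,
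\begin{gather*}
\Lambda=X^{\deg D+\deg G-\nu}\sum_{z\in Z}\prod_{i\in T}f_i(u_i)\iint S_u(\theta,\beta)\,e(-\theta\cdot\delta-\beta\cdot\gamma)\,d\theta\,d\beta,\\
S_u(\theta,\beta)=\E_x\prod_{i\notin T}f_i(x_i)\,e(\theta\cdot D(x)+\beta\cdot G(u,x)).
\end{gather*}

Let $H=H_X(\beta)$, realized by $q$. Split the range of the variables in $U$ into $O(H^{2|U|})$ cells, using residue classes modulo $q$ and intervals of length $X/H$. On a cell we may replace $x_U$ by a fixed point of the cell in $e(\beta\cdot G)$, at the cost of a factor that can be absorbed. The sum then splits as a product over $U$ times a sum over the other variables. Lemmas \ref{lem:mean} and \ref{lem:weyl} give
$$\int|S_u(\theta,\beta)|\,d\theta\ll X^{-\deg D}H^{-b-2}.$$
So the $\beta$ of height greater than $H$ contribute $O(1/H)$ to $\Lambda$. Hence there is a $\beta$ of finite height for which
$$X^{\deg D-\nu}\sum_{z\in Z}\prod_{i\in T}f_i(u_i)\,\E_x\,1_{D(x)=\delta}\prod_{i\notin T}f_i(x_i)\,e\big(\beta\cdot(G(u,x)-\gamma)\big)$$
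is appreciable. By lemma \ref{lem:mean} this sum stays finite when its terms are replaced by their absolute values. We may therefore approximate the last factor uniformly, and replace it by a product of major linear phases in $x$ and $z'$. We include the phases in $x$ and $u$ in the $f_i$, which does not affect the conclusion. For a major linear phase $\psi$ we get an appreciable integral
$$X^{\deg D}\int W(\theta)\prod_{i\notin T}\widehat f_i(\theta)\,d\theta,\qquad W(\theta)=X^{-\nu}\sum_{z\in Z}\psi(z')\prod_{i\in T}f_i(u_i)\,e(-\theta\cdot\delta).$$
Every index is outside one of the two sets $U$. Hence the $\theta$ for which one of the factors is at most $\eta$ contribute $O(\eta)$, and there is a $\theta\in\sR^a$ for which all the factors are appreciable.

The integrality of $z$ is a congruence condition on $z'$. Changing $\psi$, we can drop it, and $W(\theta)$ becomes an average over a box. Write $-\theta\cdot\delta(z')=\sum c_\xi(\theta)z'^\xi$. Separate one variable from the others, and apply twice the Cauchy--Schwarz inequality, and then (W). This shows that the coefficients of all the monomials in at least two variables are major. We may then replace these monomials by major linear phases, and the average becomes a product. By (W) again, all the $c_\xi(\theta)$ are major, except possibly the coefficients $c_{i,k}(\theta)$ of $u_i^k$. Moreover, for $i\in T$, the weight $f_i$ correlates with $e(\sum_kc_{i,k}(\theta)x^k)$ times a major linear phase.

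The coefficients of degree $k$ are rational linear functions of the part $\theta_k$ of $\theta$ of degree $k$. As $M_k$ is a $\Q$-vector space, $\theta_k$ differs by a major vector from a vector $\theta_k^0$ for which all these coefficients, except the $c_{i,k}$, are zero. The diagonal form
$$\theta_k^0\cdot D(x)+\sum_{i\in T}c_{i,k}(\theta_k^0)\,x_i^k$$
then has its coefficient vector in $\cD_k\otimes\sR$. This vector differs by a major one from the frequencies with which the $f_i$ correlate.
\end{proof}

\section{Adelic description}\label{sec:adelic}

\subsection{The limit formula}

From now on the rank is large enough for (C) and for theorem \ref{thm:inverse}. Given $X$, choose for every $k\leq d$ a $\Q$-linear complement $N_k$ of $M_k$ in $\sR$. The group $K=\prod_k\mathrm{Hom}(N_k,\T)$ is compact, and we give it the Haar measure on Baire sets. Every $y\in\N^d$ acts on $K$ by $y\kappa=(y_k\kappa_k)_k$, preserving the measure.

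Every $x\in[X]$ defines a point $\kappa(x)\in K$, by $\kappa_k(x)(\theta)=\st(\theta x^k\bmod 1)$. By (W), the map $x\mapsto(\bar x,\kappa(x))$ sends the Loeb measure to the uniform measure of $\A\times K$. The \term{projection} $\bar f$ of an internal weight is the conditional expectation of $\st f$ with respect to this map. By \eqref{eq:local}, every polynomial phase of degree at most $d$ is a continuous function on $\A\times K$, and these phases span a dense subspace of the continuous functions. We put
$$K_V=\Big\{(\kappa_1,\dots,\kappa_n)\in K^n\ \Big|\ \forall k:\forall a\in\cD_k\cap\Z^n:\sum_ia_i\kappa_{i,k}=0\Big\}.$$

\begin{proposition}\label{prop:limit}
The $n$ marginals of the product of $\mu$ with the Haar measure of $K_V$ are absolutely continuous on $\A\times K$. For all internal weights,
$$\st\Lambda(f_1,\dots,f_n)=\int_{\A^n}\int_{K_V}\prod_i\bar f_i(x_i,\kappa_i)\,d\kappa\,d\mu(x).$$
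\end{proposition}

\begin{proof}
Let first $f_i$ be a phase with major frequencies times $e(\sum_k\theta_{k,i}x^k)$, with $\theta_k\in N_k^n$. If $\theta_k\in\cD_k\otimes N_k$ for all $k$, these last factors have product $1$ on $V$ and on $K_V$, and the formula follows from (C). Otherwise the right hand side is zero, and so is the left hand side, by theorem \ref{thm:inverse} and (W). Hence the formula holds for continuous functions on $\A\times K$.

By theorem \ref{thm:inverse}, $\Lambda$ is infinitesimal if some $\bar f_i$ is zero. In particular, by overspill, $\st\Lambda$ tends to zero with $\st\E|f_i|$, uniformly in the other weights. This gives the absolute continuity. The general formula follows by approximating each $\bar f_i$ in $L^1$ with continuous weights.
\end{proof}

Suppose now that there is a monic arc at every place, so that $\mu\neq0$. A point $g\in\A^n$ is \term{admissible} if the following conditions hold:
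\begin{enumerate}
\item $g_\infty\in(0,1)^n$ is a nonsingular solution of the system;
\item for every $p$, the point $g_p$ is in the support of $\mu_p$ and has nonzero coordinates;
\item for all but finitely many $p$, these coordinates are units.
\end{enumerate}
A \term{linear solution} is a tuple $y_1,\dots,y_n\in\N^d$ with $\sum_ia_iy_{i,k}=0$ for all $k$ and all $a\in\cD_k$.

Normalize the $\mu_p$ to be probability measures. The $i$-th marginal of $\bigotimes_p\mu_p$ is a product measure with a density. By martingale convergence, its factor outside a finite set $S$ of places tends to the uniform measure in total variation as $S$ grows. In particular, for all large $p$, the support of $\mu_p$ contains a point whose coordinates are units.

\begin{corollary}\label{cor:lines}
Let $\chi$ be a finite coloring of $\N$ without monochromatic nonsingular solutions, let $W$ be a positive hyperinteger, and let $\varphi_c$ be the projection of the indicator function of $\{x\in[X]\ |\ \chi(Wx)=c\}$. For every admissible $g$ and every linear solution $y$,
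$$\prod_i\varphi_c(xg_i,\,y_i\kappa)=0\qquad\text{for almost all }(x,\kappa)\in\A\times K.$$
\end{corollary}

\begin{proof}
Apply proposition \ref{prop:limit} to the color class cut by intervals. By transfer and homogeneity, $\prod_i\varphi_c(x_i,\kappa_i)$ vanishes almost everywhere on the set where the real component is a nonsingular solution of the system.

Let $S\ni\infty$ be a finite set of places, and let $(x,\kappa)$ be uniform in $\A\times K$. Define a random point of $\A^n\times K_V$ as follows. For $v\in S$ its component is $x_vg'_v$, where $g'_v$ is distributed as $\mu_v$ conditioned on a small neighborhood of $g_v$. For $p\notin S$ its component has law $\mu_p$. Its component in $K_V$ is $(y_i\kappa)_i$ plus a uniform element of a small neighborhood of $0$. All these choices are independent. The resulting law is absolutely continuous, so the product has expectation zero.

When $S$ grows and the neighborhoods shrink, this law converges weakly to the law of $(xg_i,y_i\kappa)_i$. Its marginals on $\A\times K$ have uniformly bounded densities, up to an error tending to zero in total variation. So we can approximate $\varphi_c$ in $L^1$ by continuous functions and pass to the limit.
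\end{proof}

\subsection{A coloring at different sizes}

For a finitely supported family $u=(u_v)$ in $\N_0$ we write $\pi^u=(\pi_v^{u_v})_v\in\A$. The set $\pi^u\A$ is the \term{window} at the \term{position} $u$. A \term{phase map} of size $M$ is a map $\xi:\A\times K\to\T^{dM}$ induced by $x\mapsto(\alpha_{k,s}x^k)_{k\leq d,\,s\leq M}$, with $\alpha_{k,s}\in\sR$. Its components are
\begin{equation}\label{eq:phase}
\xi_{k,s}(x,\kappa)=\sum_v\{\alpha_{k,s,v}\,x_v^k\}_v+\kappa_k(\theta_{k,s}),
\end{equation}
with $\theta_{k,s}\in N_k$, $\alpha_{k,s,v}\in\Q_v$, and $\alpha_{k,s,p}\in\Z_p$ for almost all $p$. In the next lemma it is important that $M$, $\cP$ and $\cC$ do not depend on the positions.

\begin{lemma}\label{lem:windows}
Let $\chi:\N\to[r]$ and $\varepsilon>0$. There exist an integer $M$, a finite set $\cP$ of continuous maps $\Phi:\T^{dM}\to[0,1]^r$ with $\sum_c\Phi_c=1$, and a compact set $\cC\subset L^1(\A)$ of functions with values in $[0,r]$ and integral at most $\varepsilon$, with the following property.

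Given a probability measure on a finite set of positions, we can choose $W$ and $X$ so that the good positions have measure at least $1-\varepsilon$. Here $\varphi_c$ is defined as in corollary \ref{cor:lines}, and $u$ is \term{good} if there are $\Phi_u\in\cP$, $E_u\in\cC$ and a phase map $\xi_u$ of size $M$ such that, for almost all $x\in\A$,
$$\int_K\sum_c|\varphi_c-\Phi_{u,c}\circ\xi_u|(\pi^ux,\kappa)\,d\kappa\leq E_u(x).$$
\end{lemma}

\begin{proof}
Let $N$ be an infinite hyperinteger. Let $\Omega$ be the set of the internal vectors $\omega$, indexed by $\infty$ and by the primes up to $N$, with hyperinteger entries in $[N,2N)$. Its Loeb measure is invariant under translation by positions. Put
$$W_\omega=\prod_{p\leq N}p^{\omega_p},\qquad X_\omega=2^{-\omega_\infty}(N!)^{5N}/W_\omega,\qquad B_\omega=W_\omega\cdot[X_\omega].$$
Choose $\omega\in\Omega$ and then $z\in B_\omega$ uniformly. Consider the $\sigma$-algebra generated by the internal subsets of $\Omega$ and by the functions $\st e(\alpha(\omega)z^k)$, with $\alpha$ internal and $k\leq d$. Let $f_c(\omega,z)\in{}^*[0,1]$ be an internal lifting of the conditional expectation of $1_{\chi(z)=c}$.

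For almost all $\omega$, the difference $1_{\chi=c}-f_c(\omega,\cdot)$ has infinitesimal correlation on $B_\omega$ with every polynomial phase of degree at most $d$. Indeed, a phase whose correlation is real and almost maximal can be chosen internally in $\omega$, and it is measurable for our $\sigma$-algebra.

Approximating by functions of finitely many generators, we find $M$, $\cP$, and internal choices of $\Phi_\omega\in\cP$ and of $\alpha_{k,s}(\omega)$, such that the error
$$\sum_c\big|f_c(\omega,z)-\Phi_{\omega,c}\big((\alpha_{k,s}(\omega)z^k)_{k,s}\big)\big|$$
has mean less than $\varepsilon^2/2$. For fixed $\omega$, let $E_\omega\in L^1(\A)$ be the conditional expectation of this error with respect to $\bar x$, where $z=W_\omega x$. The map $\omega\mapsto E_\omega$ is measurable, because its integrals against continuous functions are, and $L^1(\A)$ is separable. Hence its law is tight. Together with Markov's inequality, this gives a set $\cC$ as in the statement that contains $E_\omega$ with probability greater than $1-\varepsilon$. We may suppose that $\cC$ is stable under multiplication of the variable by $\prod_p\Z_p^*$.

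By translation invariance there is an $\omega$ such that, for a set of positions $u$ of measure at least $1-\varepsilon$, the correlations on $B_{\omega+u}$ are infinitesimal and $E_{\omega+u}\in\cC$. Take $W=W_\omega$ and $X=X_\omega$. Up to a null set, $B_{\omega+u}$ is the part of $B_\omega$ over the window $\pi^u\A$, and the two coordinates $\bar x$ on it differ by the factor $\pi^u$ and by a constant element of $\prod_p\Z_p^*$. On this window, $f_c(\omega+u,\cdot)$ has projection $\varphi_c$. The required estimate follows from Jensen's inequality.
\end{proof}

\section{Partition regularity}\label{sec:main}

\subsection{Resonances}

Let $S\ni\infty$ be a finite set of places. We will use independent uniform random variables $x\in[0,\frac12]\times\prod_p\Z_p$, $\sigma_\infty\in[\frac12,1]$, and $\sigma_p\in\Z_p^*$ for the primes $p\in S$. For every $v\in S$ let $\cH_v$ be a finite dimensional space of convergent power series over $\Q_v$, and let $O_v$ be the finite set of the orders of its nonzero elements. A family of series $h_{v,k}=\sum_jh_{v,k,j}t^j\in\cH_v$, with $v\in S$ and $k\leq d$, is \term{$C$-resonant} at $\ell\in\N$ if
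$$C^{-1}\leq|\pi_v^{j\ell}h_{v,k,j}|_v\leq C\qquad\text{for some }v,k\text{ and some }j\in O_v .$$

\begin{lemma}\label{lem:oscillation}
Let $f$ be a continuous function of $(x_v,\sigma_v)_{v\in S}$, and let $\eta>0$. There exist $C$ and $\ell_0$ such that, if $\ell\geq\ell_0$ and the family is not $C$-resonant at $\ell$, the function
$$\Psi=e\Big(\sum_{v\in S}\sum_{k=1}^d\{x_v^k\,h_{v,k}(\pi_v^\ell\sigma_v)\}_v\Big)$$
satisfies $\sup|\Psi-1|\leq\eta$ or $|\E\,\Psi f|\leq\eta$.
\end{lemma}

\begin{proof}
Using the reduced echelon basis of $\cH_v$, we have
$$h_{v,k}(\pi_v^\ell\sigma)=\sum_{j\in O_v}\pi_v^{j\ell}h_{v,k,j}\,(\sigma^j+o(1)),$$
where $o(1)$ is uniform as $\ell\to\infty$ and does not depend on $h$. If all the coefficients are smaller than $C^{-1}$, then $\Psi$ is close to $1$. Otherwise one of them, with indices $v,k$, is larger than $C$. By compactness, the set where a polynomial of bounded degree is small with respect to its largest coefficient has uniformly small measure. Hence $|h_{v,k}(\pi_v^\ell\sigma_v)|_v\geq C^{1/2}$ outside a set of $\sigma_v$ whose measure tends to zero as $C,\ell\to\infty$. Now apply (H) in the variable $x_v$. The convergence is uniform, as the sections of $f$ form a compact family.
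\end{proof}

\begin{lemma}\label{lem:rare}
Let $v\in S$, let $u_1,\dots,u_s\in\Z^S$, and let $j,k$ be integers with $j\neq ku_{m,v}$ for all $m$. Let $C,\eta>0$. For $L$ large enough, and for arbitrary functions $\lambda_m:\Z^S\to\Q_v$, the proportion of the pairs $(u,\ell)\in[L]^S\times[L]$ such that
$$C^{-1}\leq\Big|\pi_v^{ku_v+j\ell}\sum_{m=1}^s\lambda_m(u+\ell u_m)\Big|_v\leq C$$
is less than $\eta$. The bound on $L$ does not depend on the $\lambda_m$.
\end{lemma}

\begin{proof}
The linear form $\nu(u,\ell)=ku_v+j\ell$ does not vanish on the vectors $(-u_m,1)$. Choose integer multiples $z_m$ of these vectors such that the values of $\nu$ at the $2^s$ subset sums of the $z_m$ differ pairwise by more than $\log_2(2^sC^2)$.

Suppose that the proportion is at least $\eta$. By the multidimensional Szemer\'edi theorem \cite{FK78}, for $L$ large our set contains the $2^s$ points $z+q\sum_m\epsilon_mz_m$, $\epsilon\in\{0,1\}^s$, for some $z$ and some $q\in\N$. The function $\lambda_m(u+\ell u_m)$ is invariant under translation by $z_m$. Hence the alternating sum of $\sum_m\lambda_m(u+\ell u_m)$ over these points is zero. But each term has absolute value within a factor $C$ of $|\pi_v|_v^{-\nu}$, so one term is larger than all the others together. This is a contradiction.
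\end{proof}

\subsection{The criterion}

Let $\cJ=\{0,\dots,J\}^n$. A \term{pattern} is a pair $a=(m,l)\in\cJ\times\N$ such that the $n$ points $a(i)$, obtained by adding $l$ to the $i$-th coordinate of $m$, are in $\cJ$.

\begin{lemma}\label{lem:ramsey}
Suppose that there is a real monic arc. For every $r$ there exist $J$ and a finite set $\cY\subset\N^d$ such that, for every $r$-coloring of $\cJ\times\cY$, there are a pattern $a$ and a linear solution $y_1,\dots,y_n\in\cY$ for which the points $(a(i),y_i)$ have the same color.
\end{lemma}

\begin{proof}
The series $x_i(t)^k$ solve the linear system with rows in $\cD_k$. Take the coefficient of $t^{kw}$. It shows that the sum of the columns with $w_i=w$ is in the real span, hence in the rational span, of the columns with $w_i<w$. This is the columns condition, so the linear system is partition regular by Rado's theorem. By Gallai's theorem, every finite coloring of $\N_0^n$ has monochromatic patterns. The lemma follows by compactness and by the product theorem of Ramsey theory, see \cite[chap. 2 and 3]{GRS90}.
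\end{proof}

\begin{theorem}\label{thm:main}
There is a number $\rho(R,d)$ with the following property. A homogeneous system with $R$ equations of degree at most $d$, any number of strict inequalities, and rank at least $\rho(R,d)$, is partition regular if and only if it has a monic arc at every place.
\end{theorem}

\begin{proof}
One implication is proposition \ref{prop:necessary}. For the other, let $x_{i,v}(t)=t^{w_{i,v}}(1+O(t))$ be the arcs, and suppose that $\chi:\N\to[r]$ has no monochromatic nonsingular solution.

\emph{Choice of the constants.} Take $\cJ$ and $\cY$ from lemma \ref{lem:ramsey}, and put $u(m)_v=\sum_im_iw_{i,v}$ for $m\in\cJ$. Let $I$ be the set of the pairs $(a,i)$, where $a$ is a pattern and $i\in[n]$. Put
$$c_0=\frac1{2r|\cY|},\qquad C_0=\max_{m\in\cJ}2^{u(m)_\infty+2},\qquad\varepsilon=\min\Big(\frac1{4|\cJ|},\ \frac{c_0}{2C_0|I|}\Big),$$
and take $M,\cP,\cC$ from lemma \ref{lem:windows}. Choose $\delta>0$ such that the maps in $\cP$ vary by less than $1/2r$ between points at distance less than $\delta$, in the maximum norm.

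Let $\zeta\geq0$ be a continuous function on $(\T^{dM})^I$, supported in the open $\delta$-neighborhood of $0$, with $\widehat\zeta\geq0$ and $\widehat\zeta(0)=1$. A product of triangular functions will do. Then $\sum\widehat\zeta=\zeta(0)$ is finite. Put $B=1+r|I|$, and choose a finite set of characters $\Theta\ni0$ such that $\sum_{\theta\notin\Theta}\widehat\zeta(\theta)<c_0/8B$.

Let $\eta>0$ be small in terms of all these data. Choose a finite $\eta$-net of $\cC$, in $L^1$, made of continuous functions with values in $[0,r]$ that depend on finitely many places. Let $S\ni\infty$ be a finite set containing these places, and so large that for $p\notin S$ the bound in (H) is less than $\eta$ and the support of $\mu_p$ contains a point $g_p$ with unit coordinates. We regard $u(m)$ as an element of $\N_0^S$.

\emph{The random points.} Let $(u,\ell)\in[L]^S\times[L]$, where $L$ will be chosen later. The position attached to $m\in\cJ$ is $u+\ell u(m)$. For a pattern $a=(m,l)$ and $v\in S$ put
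$$g^a_{i,v}(t)=t^{u(m)_v}\,x_{i,v}(t^l)=t^{u(a(i))_v}(1+O(t)).$$
With $x$ and $\sigma$ as in the previous subsection, and $\tau_v=\pi_v^\ell\sigma_v$, define points $z^a_i$ and $b_m$ of $\A$ by
\begin{align*}
z^a_{i,v}&=x_v\,\pi_v^{u_v}\,g^a_{i,v}(\tau_v),& b_{m,v}&=x_v\,\pi_v^{u_v}\,\tau_v^{u(m)_v}&&(v\in S),\\
z^a_{i,p}&=x_p\,g_{i,p},& b_{m,p}&=x_p&&(p\notin S).
\end{align*}
Let $\ell$ be large. For fixed $\sigma$, the point $z^a$ is $x$ times an admissible point. Moreover $z^a_i=\pi^{u+\ell u(a(i))}\tilde z^a_i$, where the law of $\tilde z^a_i$ on $\A$ has density at most $C_0$. At the places of $S$ we have $\tilde z^a_i=x\sigma^{u(a(i))}+o(1)$, uniformly as $\ell\to\infty$.

Apply lemma \ref{lem:windows} to the law of $u+\ell u(m)$, with $u,\ell,m$ uniform. For at least three quarters of the pairs $(u,\ell)$, all the attached positions are good. We write $\Phi_m$, $E_m$, $\xi_m$ for the data at the position attached to $m$, and we use the zero phase map at the positions that are not good. Define
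$$\Delta=\big(\xi_{a(i)}(z^a_i,0)-\xi_{a(i)}(b_{a(i)},0)\big)_{(a,i)\in I},\qquad f=c_0-\sum_{(a,i)\in I}E_{a(i)}(\tilde z^a_i).$$
When all the attached positions are good, $|f|\leq B$ and $\E f\geq c_0/2$. Replace each $E_m$ by a function of the net, and $\tilde z^a_i$ by $x\sigma^{u(a(i))}$. For large $\ell$ we obtain a continuous function $f_0$ of $(x_v,\sigma_v)_{v\in S}$ with $|f_0|\leq B$ and $\E|f-f_0|\leq2C_0|I|\eta$. It belongs to a finite family that does not depend on $L,u,\ell$.

\emph{Removing the resonances.} Let $\theta\in\Theta$. By \eqref{eq:phase},
$$e(\theta\cdot\Delta)=\Psi\prod_{p\notin S}\Psi_p .$$
Here $\Psi_p$ is a polynomial phase in $x_p$ without constant term, equal to $1$ for almost all $p$. The factor $\Psi$ is as in lemma \ref{lem:oscillation}, with
$$h_{v,k}(t)=\pi_v^{ku_v}\sum_{(a,i)\in I}\lambda^{a,i}_{v,k}\big(u+\ell u(a(i))\big)\,\big(g^a_{i,v}(t)^k-t^{ku(a(i))_v}\big).$$
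The number $\lambda^{a,i}_{v,k}(u')\in\Q_v$ is an integer combination, prescribed by $\theta$, of the coefficients $\alpha_{k,s,v}$ of the phase map at the position $u'$. We take for $\cH_v$ the span of the series in the last parentheses. These spaces and the functions $f_0$ determine $C$ and $\ell_0$ in lemma \ref{lem:oscillation}.

As the arcs are monic, the coefficient of $t^j$ in $h_{v,k}$ involves only the pairs $(a,i)$ with $ku(a(i))_v<j$. Hence lemma \ref{lem:rare} applies to $\pi_v^{j\ell}h_{v,k,j}$. There are finitely many $\theta,v,k$ and $j\in O_v$, and the bound in that lemma does not depend on the phase maps. So, for $L$ large enough, there is a pair $(u,\ell)$ with $\ell$ as large as required, with all the attached positions good, and with no $C$-resonance for any $\theta\in\Theta$. We fix this pair.

If some $\Psi_p$ is not identically $1$, then $|\E\,e(\theta\cdot\Delta)f_0|\leq B\eta$, by independence and (H). Otherwise, by lemma \ref{lem:oscillation}, this expectation is within $B\eta$ of $0$ or of $\E f_0$. As $\E f>0$, in every case
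$$\mathrm{Re}\ \E\,e(\theta\cdot\Delta)f\geq-(B+4C_0|I|)\eta .$$
Expanding $\zeta$ in its Fourier series and separating the term $\theta=0$, we get
$$\E\,\zeta(\Delta)f\geq\frac{c_0}2-\frac{c_0}8-\zeta(0)(B+4C_0|I|)\eta>0,$$
by the choice of $\eta$. So the event $\{|\Delta|<\delta,\ f>0\}$ has positive probability.

\emph{The contradiction.} By corollary \ref{cor:lines}, for almost all $(x,\sigma,\kappa)$ we have
\begin{equation}\label{eq:zero}
\prod_i\varphi_c(z^a_i,y_i\kappa)=0
\end{equation}
for all colors $c$, all patterns $a$ and all linear solutions $y$ in $\cY$. Choose $(x,\sigma)$ with $|\Delta|<\delta$ and $f>0$, such that \eqref{eq:zero} holds for almost all $\kappa$ and the estimate of lemma \ref{lem:windows} holds at all the points $\tilde z^a_i$.

Given $\kappa$, assign to $(m,y)\in\cJ\times\cY$ a color $c$ with $\Phi_{m,c}(\xi_m(b_m,y\kappa))\geq1/r$. Lemma \ref{lem:ramsey} gives a color $c$, a pattern $a$ and a linear solution $y$. By \eqref{eq:phase},
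$$\xi_{a(i)}(z^a_i,y_i\kappa)-\xi_{a(i)}(b_{a(i)},y_i\kappa)=\Delta_{a,i},$$
hence $\Phi_{a(i),c}(\xi_{a(i)}(z^a_i,y_i\kappa))\geq1/2r$ for every $i$. By \eqref{eq:zero}, one of the numbers $\varphi_c(z^a_i,y_i\kappa)$ is zero. Therefore, for almost all $\kappa$,
$$\sum_{(a,i)\in I}\ \sum_{y\in\cY}\ \sum_c|\varphi_c-\Phi_{a(i),c}\circ\xi_{a(i)}|(z^a_i,y\kappa)\geq\frac1{2r}.$$
Integrating over $K$ we find $|\cY|\sum_IE_{a(i)}(\tilde z^a_i)\geq1/2r$. This means $f\leq0$, a contradiction.
\end{proof}

\begin{corollary}
Let $F_1,\dots,F_R$ have degrees between $2$ and $d$, and suppose that all the nonzero points of $V(\C)$ are nonsingular. If $n\geq R+2\rho(R,d)$, the system is partition regular if and only if it has a monic arc at every place.
\end{corollary}

\begin{proof}
Suppose that a combination has strength $s$, with $R+2s<n$. The $F_j$ and the $2s$ factors have a common nonzero complex zero, and this point is singular. Hence the rank is at least $(n-R)/2$.
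\end{proof}

A smooth geometrically integral projective variety over $\Q$ of degree $D$ and dimension greater than $D(2D-3)$, not contained in a hyperplane, is defined by such a system with $R,d\leq D$. This follows from a theorem of Bertram, Ein and Lazarsfeld, see \cite[sect. 1]{BH17}. So the criterion holds for all these varieties, once the dimension is large in terms of $D$.

\begin{corollary}
There is an algorithm deciding the partition regularity of the homogeneous systems with rational coefficients and rank at least $\rho(R,d)$.
\end{corollary}

\begin{proof}
In the proof of proposition \ref{prop:necessary}, the compactifications and a finite number of charts covering them can be computed over $\Q$. Consider the statement that \eqref{eq:star} holds at some $\Q_v$-point of a chart, in the real case for an orthant where the $Q_j$ are positive. It follows from partition regularity, and it implies the existence of a monic arc. By theorem \ref{thm:main}, its validity at all places is equivalent to partition regularity. It is given by one first order sentence for $\R$ and one for all the fields $\Q_p$. The first is decidable by Tarski's theorem, and the truth of a sentence in every $\Q_p$ is decidable by \cite{Ax68}.
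\end{proof}

\section{Comparison with Rado's condition}\label{sec:comp}

\subsection{Equations}

Consider a system of large rank without inequalities. If $I$ is the set of the indices where $w_i$ is minimal, a monic arc gives $F(1_I)=0$, where $1_I$ is the indicator vector of $I$. For a single diagonal form this is Rado's condition. Conversely, suppose that $F(1_I)=0$ and that the columns of the Jacobian matrix indexed by $I$ have rank $R$ at $1_I$. Put $x_i=t$ for $i\notin I$. The implicit function theorem gives a monic arc at every place, so the system is partition regular.

For diagonal forms of a single degree $k$, the existence of monic arcs is equivalent to the columns condition. One implication is in the proof of lemma \ref{lem:ramsey}. For the other, the columns condition gives polynomials $y_i(t)$ with lowest coefficient $1$ that solve the linear system, and we can take $x_i=y_i(t^k)^{1/k}$. This agrees with \cite{CLP21} and \cite{Ch20}, where far fewer variables are needed.

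With different degrees the answer changes, even for diagonal forms. Let $n$ be large, let $c$ be an integer with $|c|\geq3$, and consider
$$x_1+x_2-2x_3+c\sum_{i\geq4}x_i=0,\qquad x_1^2+x_2^2-2x_3^2+c\sum_{i\geq4}x_i^2=0 .$$
Both equations satisfy Rado's condition, with the only possible set $I=\{1,2,3\}$. Dividing a monic arc by $x_3$, we may suppose $x_3=1$. Put $s_1=\sum_{i\geq4}x_i$ and $s_2=\sum_{i\geq4}x_i^2$. The system becomes
$$x_1+x_2=2-cs_1,\qquad(x_1-x_2)^2=4cs_1-2cs_2-c^2s_1^2 .$$
The leading coefficient of $s_1$ is an integer $j\in[n-3]$, and the last right hand side has leading coefficient $4cj$. Every $j$ is obtained by giving the value $t^2$ to $j$ of the variables $x_4,\dots,x_n$ and $t^3$ to the others. By theorem \ref{thm:main}, the system is partition regular if and only if, for every place $v$, one of the numbers $c,2c,\dots,(n-3)c$ is a square in $\Q_v$.

This fails at $\infty$ if $c<0$, and it fails at $c$ if $c$ is a prime greater than $n-3$. Now let $c=p_1p_2p_3$, for three distinct odd primes with $(n-3)^{1/3}<p_i\leq(n-3)^{1/2}$. No $cj$ is a rational square, so there is no monic arc with rational coefficients. Yet the system is partition regular. At $\infty$ we can take $j=1$, at $2$ an odd $j\leq7$, and at $p_i$ a multiple of $p_i$ smaller than $p_i^2$. At every other prime, the three units $cp_1,cp_2,cp_3$ have product $c^4$, hence one of them is a square.

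\subsection{Inequalities}

If $R=0$ the condition on the rank is empty, and so are the conditions at the primes. Hence any system of strict homogeneous polynomial inequalities, in any number of variables, is partition regular if and only if it has a real monic arc. The linear case was treated in \cite{HL98}. For example, for all $k,N\in\N$, every finite coloring of $\N$ has a monochromatic solution of
$$x^{2N}(x^k+y^k-z^k)^2<y^{2N+2k},\qquad Ny<x,$$
because $(1,\ t,\ (1+t^k)^{1/k})$ is a monic arc.

\end{document}
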